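\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{tikz-cd}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\B}{\mathbb B}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\A}{\mathcal A}
\newcommand{\K}{\mathcal K}
\newcommand{\C}{\mathcal C}
\newcommand{\PSh}{\mathcal P}
\newcommand{\Id}{\mathsf{Id}}
\newcommand{\CaTT}{\mathsf{CaTT}}
\newcommand{\core}[1]{\overline{#1}}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Seg}{Seg}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\sk}{sk}
\DeclareMathOperator*{\colim}{colim}

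\title{Homotopy coherent structures\\as models of type theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  We prove a homotopy hypothesis for all finitary higher algebraic structures.
  Given a theory with arities over a direct category of sorts, Grothendieck's
  method produces dependent type theories without equations, called coherators,
  whose term constructors take only pasting diagrams as inputs. We show that
  the set-valued models of any coherator form a proper combinatorial model
  category, which presents the homotopy coherent models of the original theory.
  The $\infty$-categories obtained in this way are exactly the compactly
  generated ones. The trivial theory gives the recently established homotopy
  hypothesis for $\omega$-groupoids, and other theories give fully algebraic
  models of connective spectra, $\infty$-operads and double
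  $\infty$-categories. The proof shows that the rules for pasting diagrams
  generate all natural operations, in every context.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section*{Introduction}
There are two common ways of describing a structure whose laws hold up to
coherent homotopy. The first takes spaces as given, and defines the structure as
a diagram of spaces satisfying Segal conditions. The second uses only sets: one
lists sorts of cells and operations on them, and every law is witnessed by a
further operation. Grothendieck~\cite{Gro} defined $\omega$-groupoids in the
second way, and conjectured that they describe homotopy types. This is his
\emph{homotopy hypothesis}. Its difficulty comes from the economy of the
definition. Operations are provided only for pasting diagrams of variables,
whereas homotopy theory has to handle cells whose boundaries are arbitrary
composites.

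Such definitions are naturally written as type theories without equations.
Brunerie~\cite{Bru} did so for $\omega$-groupoids, and Finster and
Mimram~\cite{FM} for $\omega$-categories, with the theory $\CaTT$. Benjamin,
Finster and Mimram~\cite{BFM} identified the models of $\CaTT$ with the
$\omega$-categories of Maltsiniotis~\cite{Mal}. They asked for a general
framework, relating type theories of this kind to monads with
arities~\cite{BMW} and covering other higher structures. For ordinary categories
of models, such frameworks are given in~\cite{Sub,Mar}. They leave open whether
the models have the intended homotopy theory.

That question has mainly been studied for $\omega$-groupoids. Ara~\cite{Ara}
developed their weak equivalences. Henry~\cite{Hen} proved a homotopy hypothesis
for theories with many more arities, and reduced Grothendieck's to a conjecture
on pushouts. Henry and Lanari~\cite{HL} treated dimension~$3$, and a recent
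preprint of OpenAI~\cite{OAI} proves both conjectures in general.
Taylor~\cite{Tay} considers $\omega$-groupoids with additional operations, and
obtains semi-model structures under a generalized pushout conjecture. In another
direction, Kapulkin and Szumi{\l}o~\cite{KS} relate finitely complete
$\infty$-categories to type theories in which path induction is a rule,
available in all contexts.

In this article we answer the question for every theory with arities $\Theta$
over a direct category of sorts. Above each sort we put a tower of identity
cells. A \emph{coherator} for $\Theta$ is a type theory without equations which
has enough terms in the contexts given by pasting diagrams. Our main result,
Theorem~\ref{thm:main}, states that the set-valued models of any coherator form
a proper combinatorial model category, and that this model category presents the
$\infty$-category of Segal presheaves of spaces on $\Theta$. The theory $\Theta$
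may be an $\infty$-category, its sorts may depend on each other, and its
operations may produce cells of low dimension from cells of high dimension. As a
result, every compactly generated $\infty$-category occurs. The homotopy
hypothesis is the case where $\Theta$ is a point, and we do not assume it. The
theory $\CaTT$ itself has no sorts of identity cells, so our theorem applies
only to its variant with such sorts.

The proof adapts Rezk's completion of Segal spaces~\cite{Rez01}. Completing a
model requires cylinders which are functorial with respect to all substitutions,
and a type theory without equations has no evident ones. However, if one
remembers a substitution only up to dimension~$k$, then duplicating the
$k$-cells is strictly functorial. We can therefore complete a model one
dimension at a time, from the top down. This settles the case of the trivial
theory on a category of sorts. The resulting completion is a left Kan extension,
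which allows us to deduce the general case by base change.

We recall theories with arities in Section~\ref{sec:arities}, and introduce type
theories without equations and coherators in Section~\ref{sec:tt}. In
Section~\ref{sec:id} we study the theory of identity cells alone. We then treat
arbitrary coherators in Section~\ref{sec:models}, which ends with applications.

\section{Theories with arities}\label{sec:arities}

\subsection{Presheaves of spaces.}
We use the language of $\infty$-categories~\cite{HTT}. We write $\PSh(\C)$ for
the presheaves of spaces on $\C$, and we identify objects with representable
presheaves and sets with discrete spaces. For presheaves $K$ and $Y$, we write
$Y(K)$ for $\Map(K,Y)$. A functor $u$ induces a restriction $u^*$ and a left Kan
extension $u_!$, which both preserve colimits.

A map of spaces is \emph{surjective} when it is so on connected components, and
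\emph{$n$-connected} when its fibers are. Thus every map is $(-2)$-connected,
and $(-1)$-connected means surjective. A map of simplicial spaces is
\emph{cartesian} when all its naturality squares are pullbacks. We need the
following standard facts.

\begin{lemma}\label{lem:real}
  \begin{enumerate}
  \item Geometric realization preserves the pullback of
    $X_\bullet\to Z_\bullet\leftarrow Y_\bullet$ if $Z_\bullet$ is constant, or
    if $Y_\bullet\to Z_\bullet$ is cartesian. In the second case,
    $Y_0\simeq Z_0\times_{|Z_\bullet|}|Y_\bullet|$.
  \item The realization of a levelwise $n$-connected map is $n$-connected. It is
    $(n+1)$-connected if the map is moreover an equivalence in level~$0$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  The first statement follows from the siftedness of $\Delta^{\mathrm{op}}$ and
  descent~\cite[\S5.5.8, \S6.1.3]{HTT}. For the second, filter the realization
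  of the underlying semi-simplicial spaces by skeleta. Level $r$ contributes a
  pushout of its pushout-product with $\partial\Delta^r\to\Delta^r$, which is
  $(n+r)$-connected.
\end{proof}

\paragraph{Categories of sorts.}
A \emph{category of sorts} is a small category $\B$ with a degree function from
its objects to $\mathbb N$, such that non-identity morphisms raise the degree
and each object receives finitely many morphisms. A \emph{$\B$-set} is a
presheaf of sets on $\B$, and its elements are its \emph{cells}. It is
\emph{finite} when it has finitely many cells, and its degree is then the
largest degree of a cell. We write $\sk_kK$ for the part of $K$ of degree at
most~$k$, and $\partial b$ for the representable $b$ without its top cell. Every
$\B$-set is built by pushouts of the inclusions $\partial b\to b$, and these are
also pushouts in $\PSh(\B)$.

\subsection{Segal presheaves.}
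Fix a category of sorts $\B$, and a full subcategory $\K$ of the finite
$\B$-sets containing the representables. Its objects are called
\emph{diagrams}. A presheaf $X$ on $\K$ is \emph{Segal} when
$X(K)\to\lim_{b\to K}X(b)$ is an equivalence for every diagram~$K$. Restriction
to $\B$ identifies the Segal presheaves on $\K$ with $\PSh(\B)$. The next
definition is the $\infty$-categorical form~\cite{CH,HM} of the one
of~\cite{BMW}.

\begin{defi}
  A \emph{theory with arities} is an essentially surjective functor
  $j:\K\to\Theta$ to a small $\infty$-category, such that $j^*$ takes
  representables to Segal presheaves. We write $\Seg(\Theta)$ for the
  $\infty$-category of presheaves $X$ on $\Theta$ such that $j^*X$ is Segal.
\end{defi}

\begin{ex}\label{ex:theories}
  The \emph{trivial theory} is $\Theta=\K$, for which $\Seg(\Theta)=\PSh(\B)$.
  Here are some others.
  \begin{enumerate}
  \item If $\B$ is a set and $\K$ consists of all finite $\B$-sets, then
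    $\Theta^{\mathrm{op}}$ is a multi-sorted Lawvere theory. Connective spectra,
    connective $E_\infty$-rings and algebras in spaces over any
    $\infty$-operad are of this form.
  \item If $\B$ is the category of globes and $\K$ consists of the globular
    pasting schemes, one can take Joyal's category $\Theta$. Its Segal
    presheaves are the flagged higher categories of~\cite{AF}.
  \item If $\B$ consists of a vertex, a horizontal edge, a vertical edge and a
    square, and $\K$ consists of the rectangular grids, then
    $\Theta=\Delta\times\Delta$ gives double Segal spaces.
  \item If $\B$ consists of an edge and the planar corollas, and $\K$ consists
    of the planar trees, then the dendroidal category gives dendroidal Segal
    spaces~\cite{CM}.
  \end{enumerate}
\end{ex}

\begin{prop}\label{prop:universal}
  An $\infty$-category is of the form $\Seg(\Theta)$, for some $\B$, $\K$ and
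  $\Theta$, if and only if it is compactly generated.
\end{prop}
\begin{proof}
  The Segal conditions involve finite limits. Hence $\Seg(\Theta)$ is an
  accessible localization of $\PSh(\Theta)$ closed under filtered colimits, and
  is compactly generated.

  Conversely, a compactly generated $\infty$-category consists of the presheaves
  on its subcategory $\Theta$ of compact objects which take finite colimits to
  limits. Choose a small quasi-category presenting $\Theta$. Let $\B$ be its
  category of simplices and injective face maps, and let $\K$ consist of all
  finite $\B$-sets. The last vertex functor $\B\to\Theta$ extends by finite
  colimits to $j:\K\to\Theta$. A presheaf taking finite colimits to limits is
  Segal. Conversely, the Segal condition for the empty diagram concerns the
  initial object. A span in $\Theta$ gives a diagram with three vertices and two
  edges, whose Segal condition says that the pushout of the span is sent to a
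  pullback.
\end{proof}

\section{Type theories without equations}\label{sec:tt}

\subsection{Sorts and arities.}
\paragraph{Identity sorts.}
We enlarge $\B$ to a category of sorts $\D$, whose objects are the pairs $(b,m)$
with $b\in\B$ and $m\in\mathbb N$, of degree $\deg b+m$. The morphisms
$(b,m')\to(b,m)$ are the morphisms $m'\to m$ of the category of globes. For
$b'\neq b$, the morphisms $(b',0)\to(b,m)$ are the morphisms $b'\to b$ of $\B$,
and there are none from $(b',m')$ when $m'>0$. Composition is determined by that
of globes and by the requirement that $p:\D\to\B$, $(b,m)\mapsto b$, be a
functor.

We identify $b$ with $(b,0)$, and write $d^+=(b,m+1)$ when $d=(b,m)$. We have
$\partial d^+=d\sqcup_{\partial d}d$. A cell of sort $d^+$ is called an
\emph{identity cell} between two parallel cells of sort~$d$. For
$X\in\PSh(\B)$, the map $p^*X(d^+)\to p^*X(\partial d^+)$ is the diagonal of
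$p^*X(d)\to p^*X(\partial d)$. In other words, the identity cells of $p^*X$ are
the paths over a fixed boundary.

\paragraph{Trivial fibrations.}
A \emph{filler} of a map $\partial d\to Y$ is an extension of it to~$d$. A map
$Y\to Z$ in $\PSh(\D)$ is a \emph{trivial fibration} when
\[
  Y(d)\to Y(\partial d)\times_{Z(\partial d)}Z(d)
\]
is surjective for every sort~$d$. For presheaves of sets, these are Makkai's
very surjective maps~\cite{Mak}. Trivial fibrations are closed under composition
and retracts. By induction on cells, they induce surjections $Y(K)\to Z(K)$ for
all finite $\D$-sets~$K$.

\begin{lemma}\label{lem:whitehead}
  Let $g:X\to X'$ be a map in $\PSh(\B)$, and let $Y\to p^*X$ be a trivial
  fibration whose composite with $p^*g$ is also a trivial fibration. Then $g$ is
  an equivalence.
\end{lemma}
\begin{proof}
  The boundary of a lifting problem for $p^*g$ can be lifted to $Y$, where the
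  problem can be solved. Hence $p^*g$ is a trivial fibration. For the sorts
  $(b,m)$, this says that $X(b)\to X(\partial b)\times_{X'(\partial b)}X'(b)$
  and all its iterated diagonals are surjective. This map is therefore an
  equivalence, and we conclude by induction on the degree of~$b$.
\end{proof}

\paragraph{Arities.}
Recall that a globular \emph{pasting scheme} $\pi$ is a globular sum of disks,
and is described by a planar tree~\cite{Mal,BFM}. It has an initial $0$-cell,
from which it is obtained by repeatedly attaching a disk along its source. For
each $m\geq0$, its $m$-dimensional source is a pasting scheme of dimension at
most $m$, which contains the initial $0$-cell and all the cells of $\pi$ of
dimension less than~$m$.

\begin{defi}
  An \emph{arity} is given by a diagram $K$, and a pasting scheme $\pi_c$ for
  each cell $c$ of~$K$. It is the $\D$-set $\Gamma$ with
  \[
    \Gamma(b,m)=\coprod_{c\in K(b)}(\pi_c)_m .
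  \]
  Sources and targets are those of $\pi_c$. The face of a cell of $\pi_c$ along
  a non-identity map $g:b'\to b$ is the initial $0$-cell of $\pi_{cg}$. We call
  $K$ the \emph{core} of $\Gamma$, and write it $\core\Gamma$.
\end{defi}

We write $\A$ for the full subcategory of $\D$-sets formed by the arities. It
contains $\D$ and $\K$. Sending $\pi_c$ to $c$ gives a projection
$\Gamma\to p^*\core\Gamma$. Since $\Gamma$ is obtained from its core by pushouts
of source maps $d\to d^+$, this projection induces an equivalence
$p_!\Gamma\simeq\core\Gamma$.

Given a functor $\A\to\C$, a presheaf $Y$ on $\C$ has an underlying presheaf
on~$\D$. We say that $Y$ is \emph{Segal} when
$Y(\Gamma)\simeq\lim_{d\to\Gamma}Y(d)$ for all arities, and that a map of
presheaves on $\C$ is a trivial fibration when the underlying map is.

\subsection{Theories and their models.}
\paragraph{Term constructors.}
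A type theory in the style of $\CaTT$ has one type constructor for each
sort~$d$, whose arguments form a substitution into the context $\partial d$. It
has no equations. A \emph{term constructor} $\alpha$ has an arity $\Gamma$, a
sort $d$, and a type $A$ of sort $d$ in the context $\Gamma$, written with
earlier constructors. It comes with the rule
\[
  \frac{\Delta\vdash\gamma:\Gamma}{\Delta\vdash\alpha[\gamma]:A[\gamma]}
\]
We need models in spaces as well as in sets, and we define them together with
the theory.

\begin{defi}
  A \emph{type theory} $\T$ is an increasing sequence of sets of term
  constructors $\T_n$, with $\infty$-categories $\Mod_\infty(\T_n)$, defined as
  follows. We have $\T_0=\emptyset$ and $\Mod_\infty(\T_0)=\PSh(\D)$. Let $F_n$
  be the left adjoint of the forgetful functor $\Mod_\infty(\T_n)\to\PSh(\D)$.
  \begin{itemize}
  \item Each $\alpha\in\T_{n+1}\setminus\T_n$ has an arity $\Gamma$, a sort $d$
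    and a type $A:\partial d\to F_n\Gamma$. For $Y\in\Mod_\infty(\T_n)$, the
    type induces a map $Y(\Gamma)\to Y(\partial d)$, written
    $\gamma\mapsto A[\gamma]$.
  \item An object of $\Mod_\infty(\T_{n+1})$ is such a $Y$ equipped, for each
    new $\alpha$, with a lift $\gamma\mapsto\alpha[\gamma]$ of this map along
    $Y(d)\to Y(\partial d)$.
  \end{itemize}
  We put $\Mod_\infty(\T)=\lim_n\Mod_\infty(\T_n)$, with free functor $F$. The
  category $\Mod(\T)$ of \emph{models} is its full subcategory on the objects
  whose underlying presheaf is discrete.
\end{defi}

The functors $Y\mapsto Y(K)$, for $K$ finite, preserve limits and filtered
colimits. Hence all these $\infty$-categories are presentable, and their limits
and filtered colimits are computed in $\PSh(\D)$. In particular the left
adjoints exist. A model is a $\D$-set with one operation for each constructor,
and $\Mod(\T)$ is locally finitely presentable. Its free objects are the usual
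term models: every cell is either a variable, or $\alpha[\gamma]$ for unique
$\alpha$ and $\gamma$, and one can reason by induction on terms~\cite{Mar}.

\paragraph{Attaching cells.}
The absence of equations has the following consequence.

\begin{prop}\label{prop:free}
  \begin{enumerate}
  \item For a $\D$-set $K$, the object $FK$ is discrete, and is thus the term
    model on~$K$. It is the colimit of the $F_nK$.
  \item Let $Y$ be a model, $K\subseteq K'$ an inclusion of $\D$-sets and
    $K\to Y$ a map. The pushout $Y\sqcup_{FK}FK'$ in $\Mod_\infty(\T)$ is
    discrete, and $Y$ maps injectively to it.
  \end{enumerate}
\end{prop}
\begin{proof}
  We first treat the theories $\T_n$, by induction. For $n=0$, a pushout of sets
  along an injection is a pushout of spaces.

  Let $Y$ be a model of $\T_{n+1}$, and let $Y_0$ be the pushout formed in
  $\Mod_\infty(\T_n)$. An \emph{instance} in a $\D$-set is a pair
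  $(\alpha,\gamma)$ of a constructor in $\T_{n+1}\setminus\T_n$ and a map from
  its arity. Put $Y_{-1}=Y$. Let $Y_{i+1}$ be obtained from $Y_i$ by attaching,
  in $\Mod_\infty(\T_n)$, one cell with boundary $A[\gamma]$ for each instance
  in $Y_i$ which is not in $Y_{i-1}$. By induction, the $Y_i$ are discrete and
  form an increasing sequence. Their union $Y'$ is a model of $\T_{n+1}$: an
  instance in $Y$ keeps its value, and any other instance takes as value the
  cell attached for it.

  Given $Z\in\Mod_\infty(\T_{n+1})$, let $M_i$ be the space of maps
  $f:Y_i\to Z$ in $\Mod_\infty(\T_n)$ equipped, for each instance in $Y_{i-1}$,
  with a path from $f(\alpha[\gamma])$ to $\alpha[f\gamma]$ over their common
  boundary. Then
  \[
    M_0\simeq\Map(Y,Z)\times_{Z(K)}Z(K')
    \qquad\text{and}\qquad
    \lim\nolimits_iM_i\simeq\Map(Y',Z).
  \]
  The fibers of $M_{i+1}\to M_i$ are products of spaces of paths with one free
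  end, so they are contractible. Hence $Y'$ is the pushout. The free objects are
  obtained in the same way, starting from $Y_0=F_nK$ with no instance evaluated.

  For the whole of $\T$, let $Y'_n$ be the pushout for $\T_n$, and let
  $Y'=\colim_nY'_n$. This is a model of $\T$ containing $Y$, and
  \[
    \Map_\T(Y',Z)\simeq\lim_m\lim_{n\geq m}\Map_{\T_m}(Y'_n,Z)
    \simeq\lim_n\Map_{\T_n}(Y'_n,Z)
    \simeq\Map_\T(Y,Z)\times_{Z(K)}Z(K').
  \]
  The same computation shows that $\colim_nF_nK$ is free on $K$.
\end{proof}

\paragraph{The nerve.}
Let $\A_\T$ be the category whose objects are the arities and whose morphisms
$\Gamma'\to\Gamma$ are the maps $F\Gamma'\to F\Gamma$. It is opposite to the
category of substitutions between arities. The \emph{nerve} of
$Y\in\Mod_\infty(\T)$ is the Segal presheaf $\nu Y=\Map(F-,Y)$ on $\A_\T$.

\begin{lemma}\label{lem:rho}
  There is a functor $\rho$ from Segal presheaves on $\A_\T$ to
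  $\Mod_\infty(\T)$, together with an equivalence $\rho\nu\simeq\mathrm{id}$,
  both over $\PSh(\D)$.
\end{lemma}
\begin{proof}
  Suppose that we have such a functor $\rho_n$ to $\Mod_\infty(\T_n)$, with
  $\rho_n\nu$ equivalent to the forgetful functor. Consider a constructor
  $\alpha$ of the next stage, a Segal presheaf $Z$ and $\gamma\in Z(\Gamma)$. By
  the Yoneda lemma, $\gamma$ is a map $\nu F\Gamma\to Z$. Applying $\rho_n$
  gives a map $F\Gamma\to\rho_nZ$ in $\Mod_\infty(\T_n)$ which extends~$\gamma$.
  The image of the generic term $\alpha[\mathrm{id}]$ is thus a filler of
  $A[\gamma]$. It is natural in $(Z,\gamma)$, and this defines $\rho_{n+1}$.
  When $Z=\nu Y$, the map is the free extension $F\Gamma\to Y$ of $\gamma$, so
  we recover $\alpha[\gamma]$. We obtain $\rho$ by passing to the limit.
\end{proof}

\subsection{Coherators.}
Let $j:\K\to\Theta$ be a theory with arities. An \emph{interpretation} of $\T$
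in $\Theta$ is a functor
\[
  N:\Seg(\Theta)\to\Mod_\infty(\T)
\]
lifting $X\mapsto p^*(X|_\B)$. We have $NX(\Gamma)\simeq X(j\core\Gamma)$. By
the Yoneda lemma, an interpretation therefore amounts to choosing, stage by
stage, for each constructor $(\Gamma,d,A)$, a filler of the image of $A$ in
$N(j\core\Gamma)$.

The functor $N$ preserves limits and filtered colimits, so it has a left
adjoint~$L$, and $LF\Gamma\simeq j\core\Gamma$. Thus $L$ restricts to a functor
\[
  u:\A_\T\to\Theta,\qquad\text{with}\qquad \nu NX\simeq u^*X .
\]

\begin{defi}
  A \emph{coherator} for $\Theta$ is a type theory with an interpretation in
  $\Theta$, such that the unit $F\Gamma\to NLF\Gamma$ is a trivial fibration for
  every arity~$\Gamma$.
\end{defi}

\begin{prop}\label{prop:exist}
  Every theory with arities has a coherator.
\end{prop}
\begin{proof}
  At stage $n+1$, add one constructor for each arity $\Gamma$, each type
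  $A:\partial d\to F_n\Gamma$, and each homotopy class of fillers of the image
  of $A$ in $N(j\core\Gamma)$. Interpret it by a filler in this class. Every map
  $\partial d\to F\Gamma$ factors through some $F_n\Gamma$, so every lifting
  problem is solved by a generic term.
\end{proof}

When $\Theta$ is an ordinary category, $j\core\Gamma$ is the strict structure
freely generated by the core of $\Gamma$. This coherator then has a single rule,
much like $\CaTT$. It provides a term $\mathrm{coh}_{\Gamma,A,\theta}[\gamma]$
whenever $A$ is a type in an arity $\Gamma$, and $\theta$ is a strict cell whose
boundary is the strict value of~$A$.

\section{A type theory for identity cells}\label{sec:id}
We now study one particular coherator for the trivial theory. Its constructors
compose identity cells, and transport other cells along them.

\subsection{The theory $\Id$.}
We define a type theory $\Id$, with free functor $G$, together with an
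interpretation $N_0$ in the trivial theory. At stage $n+1$, we add a constructor
$(\Gamma,d,A)$ whenever
\begin{itemize}
\item $d=(b,m)$, the core of $\Gamma$ is the representable $b$, and
  $\deg\Gamma\leq\deg d$,
\item the image of $A:\partial d\to G_n\Gamma$ in $p^*b$ is the boundary of the
  cell $\mathrm{id}_b\in p^*b(d)$.
\end{itemize}
This constructor is interpreted by the cell $\mathrm{id}_b$. We write
$u_0:\A_\Id\to\K$ for the resulting functor, which sends an arity to its core.

\begin{lemma}\label{lem:monotone}
  For every $\D$-set $K$, the map $G(\sk_kK)\to GK$ is bijective in degrees at
  most~$k$.
\end{lemma}
\begin{proof}
  It is injective by Proposition~\ref{prop:free}. By the condition
  $\deg\Gamma\leq\deg d$, a term of degree at most $k$ contains only variables
  of degree at most~$k$.
\end{proof}

\begin{prop}\label{prop:id}
  For every arity $\Gamma$, the map $G\Gamma\to p^*\core\Gamma$ is a trivial
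  fibration.
\end{prop}
\begin{proof}
  Let $c\in\core\Gamma(b)$, and put
  $\Gamma_c=\Gamma\times_{p^*\core\Gamma}p^*b$. This is the arity with core $b$
  which has the pasting scheme $\pi_{cg}$ at each cell $g:b'\to b$. We claim
  that
  \[
    G\Gamma_c\to G\Gamma\times_{p^*\core\Gamma}p^*b
  \]
  is an isomorphism. A cell on the right is a term $t$ of some sort $(b',m')$,
  with a map $g:b'\to b$ such that $t$ lies over $cg$. We show by induction on
  $t$ that it has exactly one preimage. This is clear for a variable. If
  $t=\alpha[\gamma]$, the arity of $\alpha$ has core $b'$, and $\gamma$ lies
  over $cg:b'\to\core\Gamma$. Hence $g$ determines a lift of $\gamma$ to the
  pullback. The cells of this lift have unique preimages, which therefore form a
  map $\gamma'$ to $G\Gamma_c$. The only preimage of $(t,g)$ is then
  $\alpha[\gamma']$.

  Now let $d=(b,m)$ have degree $k$, and let $A:\partial d\to G\Gamma$ lie over
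  the boundary of~$c$. By the claim, $A$ lifts to $G\Gamma_c$, over the boundary
  of $\mathrm{id}_b$. Replace the pasting scheme of $\Gamma_c$ at each cell
  $b'\to b$ by its source of dimension $k-\deg b'$. We get an arity
  $\Gamma'\subseteq\Gamma_c$ of degree at most $k$, with core $b$ and with the
  same $(k-1)$-skeleton. By Lemma~\ref{lem:monotone}, the lift of $A$ lands in
  $G\Gamma'$. It is therefore the type of a constructor, which gives the
  required filler.
\end{proof}

\subsection{A tower of categories.}
For $k\geq0$, let $\A^{(k)}$ be the following category. Its objects are the
arities. A morphism $\Gamma'\to\Gamma$ is a map $\core{\Gamma'}\to\core\Gamma$
together with a map $\sk_{k-1}\Gamma'\to G\Gamma$ lying over it. By
Lemma~\ref{lem:monotone}, the second map amounts to a map
$G\sk_{k-1}\Gamma'\to G\sk_{k-1}\Gamma$, so these morphisms compose. We obtain a
factorization of $u_0$:
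\[
  \A_\Id\to\cdots\to\A^{(k+1)}\to\A^{(k)}\to\cdots\to\A^{(0)}\simeq\K .
\]
In this subsection we fix $k$, and study the functor
$q:\A^{(k+1)}\to\A^{(k)}$.

\paragraph{Cylinders.}
Given a $\D$-set $K$ and $r\geq0$, we define a $\D$-set $K[r]$ by replacing each
cell $x$ of degree $k$ by a chain
\[
  x_0\to x_1\to\cdots\to x_r
\]
of parallel copies of $x$, joined by new identity cells. If a cell of higher
degree had $x$ as a face, this face becomes $x_r$ when it is taken along an
iterated source map $(b,m')\to(b,m)$, and $x_0$ otherwise.

This construction is functorial. The value of $K[r]$ at each sort is a finite
coproduct of values of $K$, so that
\begin{equation}\label{eq:cocont}
  K[r]\simeq\colim_{d\to K}d[r]\qquad\text{in }\PSh(\D).
\end{equation}
If $\Gamma$ is an arity, then $\Gamma[r]$ is an arity with the same core.
Indeed, in the tree of $\pi_c$, at each node of height $k-\deg c$, we have
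inserted $r$ leaves in each gap before, between or after the children.

The construction extends to an endofunctor of $\A^{(k+1)}$, because morphisms
there are specified only on $k$-skeleta. For $f:\Gamma'\to\Gamma$, the morphism
$f[r]$ agrees with $f$ on cores and on $(k-1)$-skeleta. It sends $x_i$ to the
term $f(x)$ in which each variable $y$ of degree $k$ is replaced by~$y_i$. For
the same reason, a map $\phi:[r]\to[r']$ gives a natural transformation
$\Gamma[r]\to\Gamma[r']$, sending $x_i$ to $x_{\phi(i)}$. We thus have a
cosimplicial endofunctor of $\A^{(k+1)}$, with $\Gamma[0]=\Gamma$, whose
composite with $q$ is constant.

For a presheaf $Y$ on $\A^{(k+1)}$, we put $Y_r(\Gamma)=Y(\Gamma[r])$.

\begin{lemma}\label{lem:formula}
  The unit $Y\to q^*q_!Y$ is naturally equivalent to $Y_0\to|Y_\bullet|$.
\end{lemma}
\begin{proof}
  The simplicial object $(q^*q_!Y)_\bullet$ is constant, so the unit induces a
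  map $|Y_\bullet|\to q^*q_!Y$ under~$Y$. Both sides preserve colimits in $Y$,
  and we may assume that $Y$ is represented by an arity $\Gamma'$. Then
  $Y_\bullet(\Gamma)$ is the \v{C}ech nerve of
  \[
    \A^{(k+1)}(\Gamma,\Gamma')\to\A^{(k)}(\Gamma,\Gamma').
  \]
  This map is surjective, by Proposition~\ref{prop:id} applied to each cell of
  degree $k$ of~$\Gamma$. Its \v{C}ech nerve therefore realizes to its codomain,
  which is $q_!Y(\Gamma)$.
\end{proof}

\begin{prop}\label{prop:step}
  If $Y$ is Segal, then $q_!Y$ is Segal and $Y\to q^*q_!Y$ is a trivial
  fibration.
\end{prop}
\begin{proof}
  For a finite $\D$-set $K$, we write $Y_r(K)$ for the space of maps from $K$ to
  the underlying presheaf of~$Y_r$. By~\eqref{eq:cocont}, we have
  $Y_r(K)\simeq Y(K[r])$. In particular $Y_r$ is Segal, and $Y_\bullet(K)$ is
  constant when $\deg K<k$.

  We claim that $Y_\bullet(d)\to Y_\bullet(\partial d)$ is cartesian when
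  $\deg d>k$. The $\D$-set $d[r]$ is obtained from $(\partial d)[r]$ by
  attaching a single cell $\iota:d\to d[r]$. Hence the square
  \[
    \begin{tikzcd}
      Y_r(d)\ar[r,"\iota^*"]\ar[d] & Y(d)\ar[d]\\
      Y_r(\partial d)\ar[r,"\iota^*"] & Y(\partial d)
    \end{tikzcd}
  \]
  is a pullback. The map $\iota$ sends each cell $x$ of degree $k$ to a copy
  $x_{\epsilon(x)}$, with $\epsilon(x)\in\{0,r\}$. Fix a vertex $i$ of $[r]$.
  For each face $\varphi:e\to d$, there is an automorphism of $e[r]$ in
  $\A^{(k+1)}$ which exchanges the copies $x_i$ and $x_{\epsilon(\varphi x)}$ of
  every cell $x$ of degree~$k$. These automorphisms are natural in $\varphi$.
  They identify the above square with the one induced by the vertex $i$, which
  is thus also a pullback. The claim follows by pasting of pullbacks.

  Let $Z$ be the underlying presheaf of $|Y_\bullet|$. We show that
  $|Y_\bullet(K)|\to Z(K)$ is an equivalence for finite $K$, by induction on the
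  degree of $K$ and then on its number of cells. This is clear when $K$ is
  empty. Otherwise, write $K=K'\sqcup_{\partial d}d$ with $d$ of maximal degree,
  so that
  \[
    Y_\bullet(K)\simeq Y_\bullet(K')\times_{Y_\bullet(\partial d)}Y_\bullet(d).
  \]
  If $\deg d\leq k$ the base is constant, and if $\deg d>k$ the right-hand map
  is cartesian. In both cases, realization preserves this pullback by
  Lemma~\ref{lem:real}, which completes the induction. Taking for $K$ an arity
  and using Lemma~\ref{lem:formula}, we see that $q_!Y$ is Segal.

  Finally, consider $Y(d)\to Y(\partial d)\times_{Z(\partial d)}Z(d)$. If
  $\deg d\leq k$, this is the surjection $Y_0(d)\to|Y_\bullet(d)|$. If
  $\deg d>k$, it is an equivalence by Lemma~\ref{lem:real}.
\end{proof}

\subsection{Completion of the models of $\Id$.}
The tower is infinite, so we need to know that cells of high degree have little
effect on a given arity.

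\begin{lemma}\label{lem:conn}
  Let $f$ be a map of presheaves on $\A^{(n+1)}$ which is an equivalence on
  arities of degree at most~$n$, and let $e\leq n$. Its left Kan extension to
  $\A^{(0)}$ is $(n-e-1)$-connected on arities of degree at most~$e$.
\end{lemma}
\begin{proof}
  Let $f_k$ be the left Kan extension of $f$ to $\A^{(k)}$. By
  Lemma~\ref{lem:formula}, we have $f_k(\Gamma)=|f_{k+1}(\Gamma[\bullet])|$,
  with cylinders taken in degree~$k$.

  We show by downward induction that $f_k$ is an equivalence on arities of
  degree less than $k$, and is $(n-k-1)$-connected on those of degree~$k$. For
  $k=n+1$, this is the hypothesis. Let $k\leq n$. If $\deg\Gamma<k$, then
  $\Gamma[\bullet]$ is constant and $f_k(\Gamma)$ is an equivalence. If
  $\deg\Gamma=k$, then $f_{k+1}(\Gamma[0])$ is an equivalence. Each $\Gamma[r]$
  has degree at most $k+1$, so $f_{k+1}(\Gamma[r])$ is $(n-k-2)$-connected.
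  Hence $f_k(\Gamma)$ is $(n-k-1)$-connected by Lemma~\ref{lem:real}.

  In particular, $f_e$ is $(n-e-1)$-connected on arities of degree at most~$e$.
  For $k<e$, the cylinders in degree $k$ preserve this class of arities, so the
  same holds for $f_{e-1},\ldots,f_0$.
\end{proof}

\begin{thm}\label{thm:base}
  For every $Y\in\Mod_\infty(\Id)$, the presheaf $X=(u_0)_!\nu Y$ on $\K$ is
  Segal, and the unit $\nu Y\to u_0^*X$ is a trivial fibration.
\end{thm}
\begin{proof}
  For each $n$, the formula $Y^{(n)}(\Gamma)=\Map(G\sk_n\Gamma,Y)$ defines a
  presheaf on $\A^{(n+1)}$. It is Segal because $\sk_n$ preserves colimits. Let
  $X_n$ be its left Kan extension to $\K$. By Proposition~\ref{prop:step},
  applied $n+1$ times, $X_n$ is Segal and the map from $Y^{(n)}$ to the
  restriction of $X_n$ is a trivial fibration.

  Let $t:\A_\Id\to\A^{(n+1)}$ be the forgetful functor. Restriction to skeleta
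  gives a map $\nu Y\to t^*Y^{(n)}$, which is an equivalence on arities of
  degree at most~$n$. The functor $t$ is bijective on morphisms out of such an
  arity. Hence the unit of $t_!\dashv t^*$ is an equivalence at these arities,
  first for representables and then for all presheaves. It follows that
  $t_!\nu Y\to Y^{(n)}$ satisfies the hypothesis of Lemma~\ref{lem:conn}. Its
  left Kan extension is a map $X\to X_n$, whose connectivity at any fixed
  diagram tends to infinity with~$n$.

  The same is then true after taking any fixed finite limit. Comparing the Segal
  maps of $X$ and $X_n$, we see that those of $X$ are arbitrarily highly
  connected, so $X$ is Segal. For a sort $d$ and $n\geq\deg d$, consider
  \[
    Y(d)\to Y(\partial d)\times_{p^*X(\partial d)}p^*X(d)
    \to Y(\partial d)\times_{p^*X_n(\partial d)}p^*X_n(d).
  \]
  The composite is surjective, and the second map is injective on connected
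  components for large~$n$. Hence the first map is surjective.
\end{proof}

\section{Models of a coherator}\label{sec:models}
In this section, $j:\K\to\Theta$ is a theory with arities and $\T$ is any
coherator for it.

\subsection{Completion of models.}
The constructors of $\T$ need not respect degrees, so the tower of the previous
section has no analogue for $\T$. We use instead a comparison with $\Id$.

\begin{lemma}\label{lem:R}
  There is a functor $R:\Mod_\infty(\T)\to\Mod_\infty(\Id)$, together with an
  equivalence $RN\simeq N_0j^*$, both over $\PSh(\D)$.
\end{lemma}
\begin{proof}
  Suppose that they have been constructed for the stage $\Id_n$, and let
  $(\Gamma,d,A)$ be a constructor of the next stage. The map
  $G_n\Gamma\to RF\Gamma$ takes $A$ to a boundary in $F\Gamma$. The
  interpretation $N_0$ provides a filler of the image of this boundary in
  $NLF\Gamma$. Since $\T$ is a coherator, there is a filler $t$ in $F\Gamma$,
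  with a path between the two fillers in $NLF\Gamma$. By the Yoneda lemma, $t$
  defines the operation on all objects of $\Mod_\infty(\T)$, and the path
  extends the equivalence.
\end{proof}

The left adjoint of $R$ takes $G\Gamma$ to $F\Gamma$. Passing to left adjoints
in the lemma gives a commutative square
\[
  \begin{tikzcd}
    \A_\Id\ar[r,"i"]\ar[d,"u_0"'] & \A_\T\ar[d,"u"]\\
    \K\ar[r,"j"] & \Theta
  \end{tikzcd}
\]
with $i^*\nu\simeq\nu R$.

\begin{prop}\label{prop:bc}
  The base change map $(u_0)_!i^*\to j^*u_!$ is an equivalence.
\end{prop}
\begin{proof}
  Both functors preserve colimits, so it suffices to evaluate them at a
  representable $\nu F\Gamma$. We get a map
  $g:(u_0)_!\nu RF\Gamma\to j^*LF\Gamma$. Its codomain is Segal, and so is its
  domain by Theorem~\ref{thm:base}. By the same theorem, $F\Gamma$ maps to the
  domain by a trivial fibration. The composite of this map with $g$ is the unit
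  $F\Gamma\to NLF\Gamma$, which is a trivial fibration because $\T$ is a
  coherator. By Lemma~\ref{lem:whitehead}, $g$ is an equivalence on $\B$, and
  therefore on~$\K$.
\end{proof}

\begin{thm}\label{thm:completion}
  For every $Y\in\Mod_\infty(\T)$, the unit $\eta:Y\to NLY$ is a trivial
  fibration.
\end{thm}
\begin{proof}
  Put $X=u_!\nu Y$. By Proposition~\ref{prop:bc} we have
  $j^*X\simeq(u_0)_!\nu RY$. By Theorem~\ref{thm:base}, the presheaf $X$ lies in
  $\Seg(\Theta)$, and the unit $\nu Y\to u^*X\simeq\nu NX$ is a trivial
  fibration. Applying the functor $\rho$ of Lemma~\ref{lem:rho}, we get a
  trivial fibration $t:Y\to NX$ in $\Mod_\infty(\T)$.

  By adjunction, $t\simeq Nh\circ\eta$ for some $h:LY\to X$. The map
  $\nu\eta:\nu Y\to u^*LY$ likewise corresponds to a map $g:X\to LY$, and
  applying $\rho$ gives $\eta\simeq Ng\circ t$. By the universal property of
  $\eta$, we have $gh\simeq\mathrm{id}$ compatibly with these homotopies. Thus
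  $\eta$ is a retract of~$t$.
\end{proof}

\subsection{The model structure.}
\paragraph{Weak equivalences.}
We now return to models in sets. Their weak equivalences can be defined without
reference to $\Theta$.

\begin{defi}
  A map of models $f:Y\to Y'$ is a \emph{weak equivalence} when, for every
  $A:\partial d\to Y$ and every filler $y'$ of $fA$, there are a filler $y$ of
  $A$ and an identity cell from $f(y)$ to~$y'$.
\end{defi}

\begin{prop}\label{prop:weq}
  A map of models $f$ is a weak equivalence if and only if $Lf$ is an
  equivalence.
\end{prop}
\begin{proof}
  By Theorem~\ref{thm:completion} and Lemma~\ref{lem:whitehead}, $Lf$ is an
  equivalence exactly when $\eta f:Y\to NLY'$ is a trivial fibration.

  Suppose that $\eta f$ is one, and take $A$ and $y'$ as above. We can lift
  $\eta(y')$ to a filler $y$ of $A$, with a path from $\eta f(y)$ to $\eta(y')$
  over their boundary. This path is an identity cell of $NLY'$, and it lifts to
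  an identity cell from $f(y)$ to $y'$.

  Conversely, suppose that $f$ is a weak equivalence. A filler of $\eta fA$
  lifts to a filler $y'$ of $fA$. Choose $y$ and an identity cell from $f(y)$ to
  $y'$. The image of this cell under $\eta$ shows that $y$ solves the lifting
  problem.
\end{proof}

\paragraph{The main theorem.}
We use the following case of Cisinski's approximation
theorem~\cite[\S7.6]{Cis}. Let $L$ be a functor from a category of cofibrant
objects to an $\infty$-category with finite colimits. Suppose that $L$ preserves
the initial object and pushouts along cofibrations, and inverts exactly the weak
equivalences. Suppose also that every map $LY\to X$ factors as $Lf$ followed by
an equivalence, for some $f:Y\to Y'$. Then $L$ is a localization at the weak
equivalences.

\begin{thm}\label{thm:main}
  Let $\T$ be a coherator for a theory with arities $\Theta$. The category
  $\Mod(\T)$ has a proper combinatorial model structure with the above weak
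  equivalences. Its cofibrations are generated by the maps $F\partial d\to Fd$,
  its trivial cofibrations are generated by the source maps $Fd\to Fd^+$, and
  every object is fibrant. The functor $L$ induces an equivalence of
  $\infty$-categories
  \[
    \Mod(\T)[W^{-1}]\simeq\Seg(\Theta),
  \]
  where $W$ is the class of weak equivalences.
\end{thm}
\begin{proof}
  Write $I$ and $J$ for the two generating sets. By
  Proposition~\ref{prop:free}, the inclusion of $\Mod(\T)$ in $\Mod_\infty(\T)$
  preserves the initial object and the pushouts of maps in $I$. It also
  preserves filtered colimits. Hence $L:\Mod(\T)\to\Seg(\Theta)$ preserves the
  initial object, filtered colimits, and pushouts along $I$-cofibrations.

  \emph{The model structure.} We check the conditions of the recognition
  theorem~\cite[Theorem~2.1.19]{Hov}. By Proposition~\ref{prop:weq}, $W$ is
  closed under retracts and has the two-out-of-three property. The maps in $J$
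  are $I$-cofibrations and are inverted by $L$. The same therefore holds for
  relative $J$-cell complexes.

  Every cell of a model has an identity cell to itself, obtained by lifting a
  constant path along the unit. Hence $I$-injective maps are weak equivalences,
  and they are $J$-injective too. Conversely, let $f:Y\to Y'$ be a
  $J$-injective weak equivalence, and let $y'$ be a filler of $fA$. Choose a
  filler $y$ of $A$ and an identity cell from $f(y)$ to~$y'$. Lift it to an
  identity cell with source $y$. The target of this lift is a filler of $A$ with
  image $y'$, so $f$ is $I$-injective.

  This gives the model structure. Every object is fibrant, because every cell is
  the source of an identity cell, and right properness follows. Left properness
  holds because $L$ preserves pushouts along cofibrations.

  \emph{The equivalence.} It remains to check the last hypothesis of the
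  approximation theorem. Let $Y$ be cofibrant, and let $Y\to NX$ correspond to a
  map $LY\to X$. Attach to $Y$ one cell for each connected component of each
  space $Y(\partial d)\times_{NX(\partial d)}NX(d)$. By
  Proposition~\ref{prop:free}, the map to $NX$ extends to the result, sending
  each new cell to a filler in the corresponding component. Repeating this
  $\omega$ times gives a cofibration $Y\to Y'$ and a map $Y'\to NX$ under $Y$.
  The latter is a trivial fibration, since each $\partial d$ is finite. By
  Theorem~\ref{thm:completion} and Lemma~\ref{lem:whitehead}, the map
  $LY'\to X$ is an equivalence.
\end{proof}

In particular, all coherators for $\Theta$ have the same homotopy theory.
Together with Propositions~\ref{prop:universal} and~\ref{prop:exist}, the
theorem also determines the scope of Grothendieck's method.

\begin{coro}
  An $\infty$-category is presented by the models of a coherator if and only if
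  it is compactly generated.
\end{coro}

\subsection{Interpretation of the theorem.}
\paragraph{Completeness of the rules.}
A context of $\T$ may contain variables whose types mention arbitrary terms. Its
term model $\Delta$ is obtained from the initial model by attaching finitely
many cells, and a type in it is a map $A:\partial d\to\Delta$. The definition of
a coherator says nothing about these contexts. Nevertheless, they contain
exactly the terms that they should.

\begin{coro}
  Consider the operations, natural in $X\in\Seg(\Theta)$, which assign to each
  map $x:\Delta\to NX$ a filler of $xA$. Every such operation is homotopic to
  the interpretation of a term of type $A$. Two terms have homotopic
  interpretations if and only if there is a term of the identity type between
  them.
\end{coro}
\begin{proof}
  By the Yoneda lemma, the space of these operations is the space of fillers of
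  $\eta A$ in $NL\Delta$. Apply Theorem~\ref{thm:completion} to $\Delta$, at the
  sorts $d$ and $d^+$.
\end{proof}

\paragraph{Grothendieck $\omega$-groupoids.}
Let $\B$, $\K$ and $\Theta$ be the terminal category. Then $\D$ is the category
of globes, the arities are the pasting schemes, and $\Seg(\Theta)$ is the
$\infty$-category of spaces. A type theory has a unique interpretation. It is a
coherator when any two parallel terms in a pasting scheme are joined by a term,
which is Grothendieck's condition. One often imposes this condition, and adds
constructors, only when the dimension of the pasting scheme is at most that of
the new term. The full condition then follows by passing to a source of the
pasting scheme, as in Proposition~\ref{prop:id}. Our weak equivalences are the
usual ones by~\cite{Ara}. Theorem~\ref{thm:main} thus recovers the homotopy
hypothesis and Henry's pushout conjecture, both proved in~\cite{OAI}.

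\paragraph{Other structures.}
Each theory of Example~\ref{ex:theories} has its own homotopy hypothesis. The
first family shows that connective spectra, connective $E_\infty$-rings and
algebras over an $\infty$-operad are presented by globular sets, or families of
them, with operations subject to no equation. The other three give fully weak
algebraic models of flagged higher categories, double Segal spaces and
dendroidal Segal spaces. Since our model structures are left proper and
combinatorial, they admit left Bousfield localizations at any set of maps.
Imposing the usual completeness and dimension conditions~\cite{Rez10,CM} gives
model structures, on the same categories of models, for $(\infty,n)$-categories,
double $\infty$-categories and $\infty$-operads.

\section*{Further Work}
Our type theories have explicit sorts of identity cells, and this is what makes
the cylinder $\Gamma[r]$ an arity. In $\CaTT$, the role of identity cells is
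played by cells which are invertible in a coinductive sense. The corresponding
cylinders are infinite and have composite boundaries, so
Lemma~\ref{lem:formula} does not apply to them. It would be interesting to
extend Theorem~\ref{thm:main} to a class of type theories in which equivalences
are definable instead of primitive.

We have also taken the theory $\Theta$ as given. One would like a syntactic
criterion for a type theory to be a coherator for some $\Theta$. By
Proposition~\ref{prop:weq}, a necessary condition is that
$F\core\Gamma\to F\Gamma$ be a weak equivalence for every arity. We expect this
condition to be sufficient for theories extending $\Id$, but we have not proved
it.

\end{document}
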